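\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\CC}{{\rm\bf C}}
\newcommand{\QQ}{{\rm\bf Q}}
\newcommand{\ZZ}{{\rm\bf Z}}
\newcommand{\FF}{{\rm\bf F}}
\newcommand{\Ad}{{\rm\bf A}}
\newcommand{\EE}{{\rm\bf E}}
\newcommand{\TT}{{\rm\bf T}}
\newcommand{\mm}{{\rm\bf m}}
\newcommand{\nn}{{\rm\bf n}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fv}{\mathfrak v}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\cusp}{\mathrm{cusp}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Her}{Her}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
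\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Non-vanishing of $p$-adic symmetric power $L$-functions]{Towers of Eisenstein series and non-vanishing of $p$-adic symmetric power $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\QQ$ be an elliptic curve without complex multiplication and let $k$ be odd. We show that the $p$-adic $L$-function of $\Sym^kE$ is non-zero for a set of primes $p$ of density one. The proof rests on a non-vanishing criterion for central values on $\GL_{2r}$ in the case of constant coefficients, where the centre is the only critical point.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

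A $p$-adic $L$-function is defined by the values it interpolates, and nothing in its construction prevents it from being zero. If there is a critical point outside the critical strip, the Euler product rules this out. If the centre is the only critical point, one has to find a non-vanishing central twist of $p$-power conductor. For elliptic curves this was done by Rohrlich \cite{Ro}.

In this paper we study the odd symmetric powers of an elliptic curve $E/\QQ$ without CM. They are automorphic \cite{NT}, so that the modular symbols of \cite{AG,KMS,Ja1,DJR} attach $p$-adic $L$-functions to them at the ordinary primes. Januszewski \cite[section 6]{Ja1} records as an open problem, already over $\QQ$, whether the $p$-adic symmetric cube is non-zero. We solve this problem for all odd powers and almost all $p$.

More precisely, fix an odd $k$ and a Dirichlet character $\psi$, which may be trivial. We show that for every $p$ in a set of primes of density one there is a character $\chi$ of conductor $p$ with
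$$
L\Big(\frac{k+1}{2},\Sym^kE\otimes\psi\chi\Big)\neq0
$$
(Theorem \ref{thm:main}). For the ordinary primes in this set the $p$-adic $L$-function is therefore non-zero, and Rohrlich's theorem holds for $\Sym^kE\otimes\psi$ on the branch of $\chi$ (Corollary \ref{cor:main}). We do not control the exceptional primes, we cannot prescribe the branch, and we work over $\QQ$ only.

Analytic methods give non-vanishing central twists on $\GL_3$ (Luo \cite{Luo}) and on $\GL_4$ (Radziwi{\l}{\l} and Yang \cite{RY}). The latter result covers $\Sym^3E$, but its conductors are composite, so it does not decide the problem above. In higher degree we know only the results of \cite{DJR,Ja2} and their variants, which need a second critical point and hence exclude elliptic curves.

We use an auxiliary prime $\ell\mid p-1$ and characters $\chi$ of order $\ell$. The $\ell$-adic Selmer groups of these twists are controlled by a height pairing in the style of Mazur and Tate \cite{MT}. We show that it is governed by the Frobenius of $p$ in a nilpotent extension, and is often non-degenerate. Killing Selmer groups by cyclic twists is an idea of Mazur and Rubin \cite{MR}; see also \cite{KN} for $L$-values on $\GL_2$ in such families. It remains to deduce the non-vanishing of the $L$-value (Theorem \ref{thm:criterion}). Here we follow the method of Eisenstein congruences of Skinner and Urban \cite{SU1,SU2} and of Wan \cite{Wan}. Their theorems in arbitrary rank assume that $0$ and $1$ are not Hodge--Tate weights, which again excludes our case. Two problems arise.

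First, the relevant Klingen Eisenstein series on $\mathrm U(r+1,r+1)$ is only an $\ell$-adic limit, and it might be zero. We therefore consider all the groups $\mathrm U(r+t,r+t)$ at once, in analogy with the theta towers of Rallis \cite{Ra}. If the $L$-value vanishes, the first non-zero member of the tower is cuspidal. That some member is non-zero follows from B\"ocherer's approach to the basis problem \cite{Bo}.

Second, the resulting congruence might be caused by a zero of a Kubota--Leopoldt function at a positive integer, and such zeros cannot be excluded at present. We use the $\ell$-adic functional equation of Siegel Eisenstein series, as in \cite{Wan}, together with a passage to another cusp, to propagate the central zero to an infinite sequence of Tate twists. Each step needs only $t=1$, where the theorem of Mazur and Wiles accounts for the Dirichlet factor, as in \cite{SU2}. Far enough out there are no Kubota--Leopoldt zeros left, and we can climb the tower.

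We use Mok's classification \cite{Mok} to descend to $\mathrm U(r,r)$. The results on which it was originally conditional are supplied by \cite{AGIKMS,HD}.

\section*{{\rm\em Notation}}

Let $\ell$ be an odd prime. We identify $\CC$ with $\CC_\ell$, and $L$ denotes a sufficiently large finite extension of $\QQ_\ell$. The integers are dense in the weight space $\cW=\ZZ/(\ell-1)\times\ZZ_\ell$. For $x\in\ZZ_\ell^\times$ and $\kappa\in\cW$ the power $x^\kappa$ is defined, and $\kappa+u$ with $u\in\ZZ_\ell$ refers to the second factor of $\cW$.

Class field theory sends uniformizers to geometric Frobenius elements $\Fr$. In this way Dirichlet characters are Galois characters. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$.

Let $K$ be an imaginary quadratic field in which $\ell$ splits, with quadratic character $\eta$ and norm $\Nm$. We write $\chi_K=\chi\circ\Nm$. Let $S$ be a finite set of primes containing $2$, $\ell$ and the primes ramified in $K$. We put $S'=S-\{\ell\}$ and assume that $\OO_K[1/S']$ is principal. All automorphic forms are unramified outside $S$. Let $\Gamma$ be the Galois group of the maximal extension of $K$ unramified outside $S$, with decomposition groups $\Gamma_\fv$.

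In sections \ref{sec:forms}--\ref{sec:criterion} we fix the following data.
\begin{itemize}
\item A Dirichlet character $\chi$, unramified outside $S'$, such that $\chi^2$ is non-trivial on $\Gamma_\fv$ for every $\fv$ above $S$.
\item A self-dual cuspidal representation $\pi$ of $\GL_{2r}(\Ad_\QQ)$, unramified outside $S'$ and cohomological with constant coefficients.
\end{itemize}
Then $\pi$ is tempered \cite{Ca}. Its Galois representation $V$, normalized by $L(s,V)=L(s+\frac12,\pi)$, is pure of weight $-1$ and crystalline with Hodge--Tate weights $1-r,\dots,r$. We assume that $V|_\Gamma$ is absolutely irreducible. We also assume that $V$ is {\em ordinary}, in the sense that locally at $\ell$ it has a subrepresentation $V^+$ with Hodge--Tate weights $1,\dots,r$. Put $V^-=V/V^+$. For a character $\theta$ of $\Gamma$ let
\begin{align*}
\Sel(V\otimes\theta)&=\ker\Big(H^1(\Gamma,V\otimes\theta)\to\bigoplus_{\fv\mid\ell}H^1(\Gamma_\fv,V^-\otimes\theta)\Big),\\
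\Sel(\theta)&=\ker\Big(H^1(\Gamma,\theta)\to\bigoplus_{\fv\mid\ell}H^1(\Gamma_\fv,\theta)\Big).
\end{align*}

\section{$\ell$-adic modular forms on unitary groups}\label{sec:forms}

Let $G_m/\QQ$ be the unitary group of $w_m=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ on $K^{2m}$. We write $(c_g,d_g)$ for the lower blocks of $g\in G_m$. The Siegel parabolic $P_m=M_mN_m$ is generated by the elements $\mm(b)=\diag(b,(b^*)^{-1})$ and $\nn(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, where $x\in\Her_m$ is Hermitian. Modular forms of {\em weight} $\kappa$ are the holomorphic forms $F(Z,g)$, $g\in G_m(\Ad^{\rm f})$, for the automorphy factor
$$
\big(\det(\gamma)^{-1}\det(c_\gamma Z+d_\gamma)^2\big)^\kappa .
$$
They are the sections of the $\kappa$-th power of the Hodge line bundle.

Fix a neat tame level $\cU\subseteq G_m(\Ad^{{\rm f},\ell})$. By a {\em classical} form we mean one invariant under $\cU N_m(\ZZ_\ell)$. For $g=(g^\ell,\mm(b))\in G_m(\Ad^{{\rm f},\ell})\times M_m(\ZZ_\ell)$ we expand
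$$
\Nm(\det b)^\kappa F(Z,g)=\sum_{\beta\geq0}a_\beta(F,g)\exp(2\pi i\tr\beta Z).
$$
Then
\begin{equation}\label{eq:levi}
a_\beta(F,\mm(\gamma)g)=a_{\gamma^*\beta\gamma}(F,g)\qquad(\gamma\in\GL_m(\OO_{K,(\ell)})).
\end{equation}
As $\OO_K[1/S']$ is principal, it suffices to consider $g^\ell\in G_m(\QQ_{S'})$, and a singular $\beta$ may be assumed to have first row zero.

Let $\cV_m$ be the completion of the span of the expansions of all classical forms for the norm $\sup_{\beta,g}|a_\beta(F,g)|_\ell$. Let $\cV_m^\cusp$ be the subspace where $a_\beta=0$ for all singular $\beta$. The group $M_m(\ZZ_\ell)$ acts by right translation on the functions $a_\beta$. We write $\langle z\rangle$ for the action of its centre $\OO_{K,\ell}^\times$, and $\cV_{m,\kappa}$ for the subspace on which it acts by $\Nm(\det b)^\kappa$.

By the $q$-expansion principle $\cV_m$ is the ring of functions on the Igusa tower, and $\cV_{m,\kappa}$ is the space of forms of weight $\kappa$ on the ordinary locus. The latter is affine in the minimal compactification. We recall the standard consequences; see \cite[chapter 8]{Hi}, \cite[section 2]{EHLS} and, for cusp forms with our level structures, \cite[section 6.1]{HLTT}.

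\begin{proposition}\label{prop:igusa}
All these spaces are defined over a field $L$ depending on $\cU$, and the following hold.
\begin{enumerate}
\item[(a)] The classical cusp forms of weight $\geq2m$ span a dense subspace of $\cV_m^\cusp$.
\item[(b)] Every element of $\cV_{m,\kappa}$ (resp.\ $\cV_{m,\kappa}^\cusp$) is a limit of forms (resp.\ cusp forms) of level $\cU G_m(\ZZ_\ell)$, whose weights tend to $\infty$ and converge to $\kappa$ in $\cW$.
\item[(c)] Some power of the Hasse invariant, with exponent prime to $\ell$, lifts to a classical form $\Ha\equiv1$ of level prime to $\ell$.
\item[(d)] The reductions of the integral $L$-rational elements of the $\cV_{m,\kappa}$, $\kappa\in\ZZ$, span a finitely generated algebra $\bar R$ over the residue field of $L$.
\end{enumerate}
\end{proposition}

On classical forms of weight $\kappa$ we define
$$
U=\ell^{2m(\kappa-m)}\sum_{x\in\Her_m(\ZZ_\ell/\ell^2)}\nn(x)\mm(\ell),
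$$
acting by right translation at $\ell$. For $\ell$-integral $\beta$ we have
$$
a_\beta(UF,g)=a_{\ell^2\beta}\big(F,(\mm(\ell)^{-1}g^\ell,g_\ell)\big).
$$
Hence $U$ and the ordinary projector $e=\lim U^{j!}$ extend to $\cV_m$. A form is determined by finitely many of its $q$-expansions. If $j$ is sufficiently divisible and $Q=\ell^{2j}$, then $U^j$ acts on each of them by $a_\beta\mapsto a_{Q\beta}$, and
\begin{equation}\label{eq:frob}
U^j(x^Qy)=x\,U^j(y)\qquad(x,y\in\bar R).
\end{equation}

\begin{lemma}\label{lem:finite}
The space $e\cV_{m,\kappa}$ is finite-dimensional.
\end{lemma}

\begin{proof}
We argue as in \cite{An}. Filter $\bar R$ by the degree in a finite set of generators. By \eqref{eq:frob} we have $\deg U^jx\leq Q^{-1}\deg x+C$ with a constant $C$. The reduction of an ordinary form is periodic under $U^j$, so its degree is bounded.
\end{proof}

Let $\Pi$ be an irreducible representation generated by a classical cusp form of weight $\kappa\geq2m$. By \cite[Theorem 2.3.3]{ACC} there is a semisimple $2m$-dimensional representation $W$ of $\Gamma$ with the following properties. At both places above $\ell$ it is de Rham with Hodge--Tate weights
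$$
1-\kappa,\dots,m-\kappa\quad\text{and}\quad\kappa-m+1,\dots,\kappa .
$$
At every split place $\fv$, including those above $\ell$, it corresponds to $\Pi_\fv\otimes|\cdot|^{1/2}$ under the local Langlands correspondence. For split $\fv$ outside $S$ let $H_\fv(X)$ be the Hecke polynomial which acts on $\Pi$ as $\det(X-\Fr_\fv\mid W)$.

\begin{lemma}\label{lem:ordinary}
Assume that $\Pi$ contains non-zero ordinary forms of weight $\kappa$.
\begin{enumerate}
\item[(a)] The operators $U$ and $\langle z\rangle$ act on these forms by scalars.
\item[(b)] For $\fv\mid\ell$ there is a $\Gamma_\fv$-stable $W_\fv^+\subseteq W$ with Hodge--Tate weights $\kappa-m+1,\dots,\kappa$. The character $\delta=(\det W_\fv^+)_{\fv\mid\ell}$ of $K_\ell^\times$ satisfies
$$
\delta(\ell)=U,\qquad\delta(z)=\langle z\rangle\Nm(z)^{-m(m-1)/2}\quad(z\in\OO_{K,\ell}^\times).
$$
\item[(c)] No non-zero subrepresentation of $W$ has only positive Hodge--Tate weights at both places above $\ell$.
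\end{enumerate}
\end{lemma}

\begin{proof}
The ordinary vectors embed into the Jacquet module of $\Pi_\ell$ along $P_m$. There $U$ is the product of the two operators $U_\fv=\ell^{m\kappa}\mm(\ell_\fv)$, $\fv\mid\ell$. Let $\sigma_1\otimes\sigma_2$ be a constituent of the normalized Jacquet module of $\Pi_\fv$. The slopes of $W|_{\Gamma_\fv}$ which come from $\sigma_1$ have sum $\ord_\ell(U_\fv)-\sum_{j=\kappa-m+1}^\kappa j$. Since the Newton polygon lies above the Hodge polygon, $U_\fv$ is integral.

If $U$ is a unit, the two polygons therefore touch at $m$. The slopes of $\sigma_1$ are then at most $m-\kappa-1$, and those of $\sigma_2$ at least $\kappa-m$. So $\sigma_1$ defines a weakly admissible subobject, whose determinant is read off from the central character of $\sigma_1$. This gives (b). The cuspidal supports of $\sigma_1$ and $\sigma_2$ are disjoint and determined by the slopes. By the geometric lemma there is just one such constituent, which gives (a).

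The determinant of a $t$-dimensional subrepresentation as in (c) is an algebraic Hecke character. At a split unramified $\fv\mid v$ it has complex absolute value at most $v^{-t(\kappa-m+1)}$. As $\Pi_\fv$ is unitary, the eigenvalues of $\Fr_\fv$ have absolute value at least $v^{-m}$. This contradicts $\kappa\geq2m$.
\end{proof}

\section{A family of Siegel Eisenstein series}\label{sec:eisenstein}

Let $I_{n,v}(\chi,s)$ be the space of smooth functions on $G_n(\QQ_v)$ with
$$
f(\nn(x)\mm(b)g)=\chi_K(\det b)\,|\det b|_K^s\,f(g).
$$
By a {\em section} $f$ we mean a family $f(s)\in\bigotimes_{v\in S'}I_{n,v}(\chi,s)$ of fixed level, whose values are Laurent polynomials in the $v^{-s}$. Given also $f_\ell$, let $\cE_n(\kappa,f\otimes f_\ell)$ be the value at $s=\kappa$ of the Siegel Eisenstein series of weight $\kappa$, spherical outside $S$. It converges for $\kappa>n$, and the centre of symmetry is $s=n/2$.

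For $\det\beta\neq0$ the $\beta$-th Fourier coefficient is the product of the local integrals
$$
W_\beta(f_v,g)=\int f_v(w_n\nn(x)g)\,\mathbf e_v(-\tr\beta x)\,dx,
$$
where $\mathbf e$ is the standard additive character. These are entire in $s$. We recall from \cite[sections 13--19]{Sh} their values at $s=\kappa\geq n/2$. At infinity we get $0$ unless $\beta>0$, and in that case the coefficient of $\exp(2\pi i\tr\beta Z)$ is
$$
c_n(\det\beta)^{2\kappa-n}\prod_{j=0}^{n-1}\frac{(2\pi i)^{2\kappa-j}}{(2\kappa-j-1)!},
$$
with $c_n\neq0$ independent of $\kappa$. At $v\notin S$ we get
$$
F_v\big(\beta,\chi^2(v)v^{-2\kappa}\big)\prod_{j=0}^{n-1}L_v(2\kappa-j,\chi^2\eta^j)^{-1},
$$
where $F_v(\beta,X)\in\ZZ[X]$ is the Siegel polynomial. At $v\in S'$ the integral is a finite sum \cite{Ka}.

For a Schwartz function $\Xi$ on $\Her_n(\QQ_v)$ let $f^\Xi$ be the element of $I_{n,v}$ which is supported on the big cell and has $W_\beta(f^\Xi,1)=\Xi(\beta)$. If $\Xi$ is supported on non-singular matrices, then an Eisenstein series with the component $f^\Xi$ has no singular Fourier coefficients at any $g$ with $g_v\in P_n(\QQ_v)$. Indeed $f^\Xi$ is fixed by a measure on $N_n(\QQ_v)$ whose Fourier transform vanishes on singular matrices.

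At $\ell$ we put
$$
f_0(g)=\chi_K(\det d_g)^{-1}|\det d_g|_K^{-s},\qquad f^\circ(g)=\int_{\Her_n(\ZZ_\ell)}f_0(g\nn(x))\,dx .
$$
The integral converges for ${\rm Re}(s)<0$. It is the image of a function supported on $P_nw_nN_n(\ZZ_\ell)$ under the standard intertwining operator. So it is fixed by the Siegel parahoric, rational in $\ell^{-s}$, and regular at the integers because $\chi^2(\ell)\neq1$. The definition shows that $f^\circ$ restricts to $f^\circ$ on $G_{n-1}$. By the functional equation of Godement and Jacquet \cite{GJ} for the character $\chi_\ell^2\circ\det$, the integral $W_\beta(f^\circ,1)$ is $0$ for non-integral $\beta$, and otherwise equals
$$
\chi_\ell^2(\det\beta)\,|\det\beta|_\ell^{2s-n}\prod_{j=0}^{n-1}\frac{1-\chi^2(\ell)\ell^{j-2s}}{1-\chi^{-2}(\ell)\ell^{2s-j-1}} .
$$

With $a=2\kappa-j$ and $\kappa>n$ we define
$$
\lambda_j(\kappa)=\frac{(a-1)!}{(2\pi i)^{a}}\big(1-\chi^{-2}(\ell)\ell^{a-1}\big)L^{S'}(a,\chi^2\eta^j),
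$$
$$
\EE_n(\kappa,f)=\lambda_0(\kappa)\cdots\lambda_{n-1}(\kappa)\,\cE_n(\kappa,f\otimes f^\circ).
$$
For $\ell$-integral $\beta>0$ the coefficient $a_\beta$ of $\EE_n(\kappa,f)$ at $(g_{S'},\mm(b))$ is then
\begin{equation}\label{eq:coeff}
\begin{split}
c_n\Nm(\det b)^\kappa\chi_\ell^2(\det\beta)&\big(\det\beta\cdot|\det\beta|_\ell\big)^{2\kappa-n}\\
&\cdot W_\beta(f(\kappa),g_{S'})\prod_{v\notin S}F_v\big(\beta,\chi^2(v)v^{-2\kappa}\big).
\end{split}
\end{equation}
The singular coefficients are given by Siegel's operator $\Phi$:
\begin{equation}\label{eq:phi}
\Phi\,\EE_n(\kappa,f)=\lambda_{n-1}(\kappa)\,\EE_{n-1}(\kappa,f|_{G_{n-1}}).
\end{equation}

By the functional equation, $\lambda_j(\kappa)$ is the Kubota--Leopoldt value
$$
\big(1-\chi^{-2}(\ell)\ell^{a-1}\big)L(1-a,\chi^{-2}\eta^j)
$$
times a non-zero constant, the $\kappa$-th power of an $\ell$-adic unit, and the inverse Euler factors at $S'$. So \eqref{eq:coeff}, \eqref{eq:phi} and induction on $n$ show that all Fourier coefficients have the form $\int_{\ZZ_\ell^\times}x^\kappa\,d\mu$ with uniformly bounded measures $\mu$. Therefore $\EE_n(\kappa,f)\in\cV_{n,\kappa}$ is defined for all $\kappa\in\cW$. It is locally analytic in $\kappa$, and \eqref{eq:coeff} and \eqref{eq:phi} persist.

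For a continuous function $\Xi$ on $\Her_n(\ZZ_\ell)$ and $F\in\cV_n$ define $F^\Xi$ by
$$
a_\beta\big(F^\Xi,(g^\ell,\mm(b))\big)=\Xi(b^*\beta b)\,a_\beta\big(F,(g^\ell,\mm(b))\big).
$$
For classical $F$ and locally constant $\Xi$ this is a linear combination of translates of $F$ under $N_n(\QQ_\ell)$. Hence $F^\Xi\in\cV_n$ in general. We call $\Xi$ {\em regular} if it is supported on the matrices with unit determinant. A tilde on $\EE$ or $\cE$ indicates that $\chi$ is replaced by $\chi^{-1}$.

\begin{lemma}\label{lem:regular}
Let $\Xi$ be regular and $\kappa\in\ZZ$.
\begin{enumerate}
\item[(a)] If $2\kappa\geq n$ and $\Xi$ is locally constant, then $\cE_n(\kappa,f\otimes f^\Xi)$ is defined and is a classical form. It equals $\EE_n(\kappa,f)^\Xi$ up to a non-zero constant.
\item[(b)] There is a bijection $f(\kappa)\mapsto\tilde f(n-\kappa)$ between the induced representations at $S'$ for $(\chi,\kappa)$ and for $(\chi^{-1},n-\kappa)$ such that
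$$
\tilde\EE_n(n-\kappa,\tilde f)^\Xi=\EE_n(\kappa,f)^{\Xi\cdot\det^{n-2\kappa}}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $g_\ell\in P_n(\QQ_\ell)$ only non-singular $\beta$ contribute to the series in (a), and these $g$ determine it. The values $L^S(2\kappa-j,\chi^2\eta^j)$ are finite and non-zero. So the series has no pole at $s=\kappa$, and we compare its coefficients with \eqref{eq:coeff}.

For $v\in S'$ we have $\chi_v^2\neq1,\eta_v$. By \cite{KS} the normalized intertwining operator $f_v\mapsto\tilde f_v$ is then an isomorphism at $s=\kappa$. After scaling it satisfies
$$
W_\beta(\tilde f_v,g)=(\chi_v^{-2}\eta_v^{n-1})(\det\beta)\,|\det\beta|_v^{n-2\kappa}\,W_\beta(f_v,g).
$$
The Siegel polynomials satisfy the same functional equation. If $\det\beta$ is positive and a unit at $\ell$, the product of these factors over all primes $v\neq\ell$ is $(\det\beta)^{2\kappa-n}$. Now (b) follows from \eqref{eq:coeff}.
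\end{proof}

\section{Hecke relations and the Eisenstein tower}\label{sec:tower}

For $t\geq0$ put $m=r+t$ and $n=m+r$. We embed $G_m\times G_r$ into $G_n$ by $(Z_1,Z_2)\mapsto\diag(Z_1,Z_2)$, and write accordingly $\beta=\left(\begin{smallmatrix}\beta_1&x\\x^*&\beta_2\end{smallmatrix}\right)$. Let $\mathfrak X_m$ be the set of $x\in\OO_{K,\ell}^{m\times r}$ which have rank $r$ modulo both primes above $\ell$. A continuous function $h$, supported on $\mathfrak X_m$, is {\em $\kappa$-admissible} if
$$
h(xb)=\Nm(\det b)^{r-\kappa}h(x)\qquad(b\in\GL_r(\OO_{K,\ell})).
$$
Using minors we find a continuous $\Delta:\mathfrak X_m\to\ZZ_\ell^\times$ with $\Delta(xb)=\Nm(\det b)\Delta(x)$. Multiplication by its powers puts every admissible function into an analytic family $h_\kappa$. Regarding $h$ as a function of $\beta$, we define
$$
F_t(\kappa,f,h)=\EE_n(\kappa,f)^h\big|_{G_m\times G_r}\;\in\;\cV_m\mathbin{\hat\otimes}\cV_{r,r},
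$$
with tame levels depending on $f$. Finally let
$$
A_\kappa=\bigoplus_{j=0}^{t-1}\chi\varepsilon^{\kappa-r-j},\qquad B_\kappa=A_\kappa^\vee(1).
$$

\begin{lemma}\label{lem:hecke}
With superscripts indicating the variable, $F=F_t(\kappa,f,h)$ satisfies
$$
\langle z\rangle^{(1)}F=\Nm(z)^{r^2+t\kappa}F,\qquad U^{(1)}F=\chi(\ell)^{2t}U^{(2)}F,
$$
$$
H_\fv^{(1)}(X)F=\det(X-\Fr_\fv\mid A_\kappa\oplus B_\kappa)\,H_{\bar\fv}^{(2)}(X)F .
$$
\end{lemma}

\begin{proof}
The first relation holds because $m\kappa+r(r-\kappa)=r^2+t\kappa$. We prove the others for an integer $\kappa>n$ and any locally constant $h$, admissible or not. The general case follows by continuity.

The component at $\ell$ is obtained by integrating the translates of $f_0$ against a measure on $N_n(\QQ_\ell)$. Its Fourier transform is $\mathbf 1(\beta_1)h(x)\mathbf 1(\beta_2)$, where $\mathbf 1$ is the characteristic function of the integral matrices. Moreover $\mm(b)$ acts on $f_0$ by $\chi_K(\det b)|\det b|_K^\kappa$. So $U^{(1)}$ and $U^{(2)}$ both replace this Fourier transform by $\mathbf 1(\beta_1)h(\ell x)\mathbf 1(\beta_2)$, multiplied by $\chi(\ell)^{2m}$ and $\chi(\ell)^{2r}$ respectively.

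The group $G_m\times G_r$ has a dense open orbit $P_n\gamma_0(G_m\times G_r)$ in $G_n$. Its stabilizer consists of the pairs $(q,q')$, where $q$ lies in the parabolic subgroup of $G_m$ with Levi factor $\GL_t\times G_r$, and $q'$ is the $G_r$-component of $q$, conjugated by $\diag(1,-1)$. Under the stabilizer the spherical function $f_v(\gamma_0(g_1,g_2))$ transforms by the character $\chi_K|\cdot|_K^\kappa\circ\det$ of $\GL_t$. Hence a Hecke operator in $g_1$ acts like the adjoint of its partial Satake transform in $g_2$. The $i$-th coordinate of $\GL_t$ contributes the Satake parameter $\chi|\cdot|^{\kappa-m+i-1/2}$ and its inverse. This is the last relation.
\end{proof}

{\em For the rest of this section we assume that}
\begin{equation}\label{eq:zero}
L(\tfrac12,\pi\otimes\chi)\,L(\tfrac12,\pi\otimes\chi\eta)=0 .
\end{equation}
Let $\alpha$ be the square of the value at $\ell$ of the character $\det V^+$ of $\QQ_\ell^\times$. This is an $\ell$-adic unit.

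\begin{proposition}\label{prop:bottom}
There is a linear form $\Lambda$ on $\cV_{r,r}$, defined and continuous at every tame level, and non-zero on $\cV_{r,r}^\cusp$, such that
$$
\Lambda\circ U=\alpha\Lambda,\qquad\Lambda\circ H_\fv(X)=\det(X-\Fr_\fv\mid V)\Lambda,
$$
and $(1\otimes\Lambda)F_0(r,f,h)=0$ for all $f$ and $h$.
\end{proposition}

\begin{proof}
The base change $\pi_K$ is cuspidal, conjugate self-dual and cohomological. By \cite[section 2.5]{Mok} it is a simple generic parameter for $G_r$, and every member of its packet is automorphic. So there is an everywhere tempered cuspidal representation $\sigma$ of $G_r$ with base change $\pi_K$, which is unramified outside $S'$ and generated by holomorphic forms of weight $r$. The Jacquet module of $\sigma_\ell=\pi_\ell$ has a constituent corresponding to $(V^+,V^-)$. As in Lemma \ref{lem:ordinary} it gives a non-zero $\varphi\in\sigma\cap\cV_{r,r}$ with $U\varphi=\alpha\varphi$.

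Let $\cU$ be the tame level of $\varphi$, and let $Y\subseteq e\cV_{r,r}$ be the generalized eigenspace containing $\varphi$ for $U$ and the $H_\fv$. Averaging over $\cU$ and Lemma \ref{lem:finite} give a projection onto $Y$ at every tame level.

We claim that $Y$ is cuspidal. Choose $\fv\mid v$ split and trivial in a sufficiently deep ray class group of $K$. If $F$ has weight $\kappa$ and level $\cU G_r(\ZZ_\ell)$, then $K_\fv^\times$ acts by $|\cdot|^\kappa$ on the constant term of $F$ along the parabolic subgroup with Levi factor $\GL_1\times G_{r-1}$. So $H_\fv(v^{r-1-\kappa})F$ is cuspidal. By Proposition \ref{prop:igusa}(b), $H_\fv(v^{-1})$ maps $\cV_{r,r}$ into $\cV_{r,r}^\cusp$. It is invertible on $Y$ since $V$ has weight $-1$. This proves the claim.

Let $\Xi_0$ be the characteristic function of the set of $\beta\in\Her_{2r}(\ZZ_\ell)$ with $x$ invertible and $\beta_2\equiv0\bmod\ell$. It is regular. By Lemma \ref{lem:regular}(a), $U^{(2)}F_0(r,f,h)$ is a multiple of $U^{(2)}$ applied to the restriction of the classical form $\cE_{2r}(r,f\otimes f^{\Xi_0})$. By the doubling method \cite{GPR,Li}, the Petersson product of this restriction with a form in $\sigma$ is the value at $s=r$ of
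$$
\frac{L^S(s-r+\frac12,\pi_K\otimes\chi_K)}{\prod_{j=0}^{2r-1}L^S(2s-j,\chi^2\eta^j)}
$$
times the local zeta integrals at $S\cup\{\infty\}$. These converge absolutely near $s=r$ because $\sigma$ is tempered \cite[Lemma 7.2]{Ya}. So the product vanishes by \eqref{eq:zero}.

Thus, in the second variable, $F_0(r,f,h)$ projects into the subspace $Y'$ of classical elements of $Y$ orthogonal to $\sigma$. This subspace is stable under $U$ and the $H_\fv$, and $\varphi\notin Y'$. We take for $\Lambda$ an eigenvector in the dual of $Y/Y'$.
\end{proof}

The {\em Eisenstein tower} consists of the spaces
$$
\cK_t(\kappa)=\big\langle(1\otimes\Lambda)F_t(\kappa,f,h)\big\rangle_{f,h}\qquad(t\geq0).
$$
By \eqref{eq:levi} and \eqref{eq:phi} we have

\begin{lemma}\label{lem:tower}
For $t\geq1$ every singular Fourier coefficient of $(1\otimes\Lambda)F_t(\kappa,f,h_\kappa)$ is $\lambda_{2r+t-1}(\kappa)$ times a Fourier coefficient of an analytic family in $\cK_{t-1}(\kappa)$.
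\end{lemma}

Indeed, if the first row of $\beta_1$ is zero, then so is that of $x$, and the restriction of $h_\kappa$ to such $x$ is again admissible. The next result shows that zeros travel to the left.

\begin{proposition}\label{prop:shift}
If $\kappa\leq r$ is an integer and $\cK_1(\kappa)=0$, then $\cK_0(\kappa-1)=0$.
\end{proposition}

\begin{proof}
We begin with a remark. Let $\Xi(\beta)$ be continuous, supported on $x\in\mathfrak X_m$, and of the same weight under $M_r(\ZZ_\ell)$ as a $\kappa$-admissible function. Since $\Lambda=\alpha^{-j}\Lambda\circ U^j$ for all $j$, the form $(1\otimes\Lambda)(\EE_n(\kappa,f)^\Xi|_{G_m\times G_r})$ depends only on the restriction of $\Xi$ to $\beta_2=0$. For fixed $\beta_1$ this restriction is admissible. So the form vanishes if $\cK_t(\kappa)=0$.

Put $\kappa^*=2r+1-\kappa$. Write $\beta\in\Her_{2r+1}$ as $\left(\begin{smallmatrix}\beta_{11}&y\\y^*&\beta'\end{smallmatrix}\right)$, and let $x_0$ be the upper right $r\times r$ block of $\beta'\in\Her_{2r}$. Let $\Xi_1$ be the characteristic function of the set where $\beta_{11}$ is a unit, $y\equiv0\bmod\ell$ and $\Xi_0(\beta')=1$. Let $h_0=\Nm(\det x_0)^{r-\kappa^*}$, extended by zero to non-invertible $x_0$. For forms $F$ of weight $\kappa^*$ on $G_{2r}$, invariant under the last factor $M_r(\ZZ_\ell)$, we put
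$$
D(F)=(1\otimes\Lambda)\big(F^{h_0}|_{G_r\times G_r}\big).
$$

By Lemma \ref{lem:regular}(a) the series $\cE=\tilde\cE_{2r+1}(\kappa^*,\tilde f\otimes f^{\Xi_1})$ is classical. By Lemma \ref{lem:regular}(b) and the remark, $1\otimes\Lambda$ kills $\cE^{h_0}|_{G_{r+1}\times G_r}$. Write
$$
\cE|_{G_1\times G_{2r}}=\sum_iF_i'\otimes F_i''
$$
with finitely many linearly independent classical forms $F_i'$. Restricting from $G_{r+1}$ to $G_1\times G_r$ we get $\sum_iF_i'\otimes D(F_i'')=0$. Hence $D(F_i'')=0$ for all $i$.

Now we go to another cusp in the first variable. Translate $\cE$ by $w_1\in G_1(\QQ_\ell)$ and apply $\Phi$. The result is a linear combination of the $F_i''$, so it is killed by $D$. On the other hand, the constant term of a Siegel Eisenstein series along the parabolic subgroup with Levi factor $\GL_1\times G_{2r}$ has two terms, with exponents $s$ and $2r+1-s$ on $\GL_1$. The first is the Eisenstein series of the restricted section. Only the exponent $\kappa^*$ occurs in a holomorphic form of weight $\kappa^*$, so the second term vanishes at $s=\kappa^*$. Furthermore $g\mapsto f^{\Xi_1}((w_1,g))$ is a positive multiple of $f^{\Xi_0}$, and restriction of sections at $S'$ is surjective. We conclude that $D$ kills $\tilde\cE_{2r}(\kappa^*,f'\otimes f^{\Xi_0})$ for every $f'$.

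Finally we apply Lemma \ref{lem:regular} on $G_{2r}$, noting that $2r-\kappa^*=\kappa-1$. It shows that $1\otimes\Lambda$ kills the restriction of $\EE_{2r}(\kappa-1,f)^\Xi$ for every $f$, where $\Xi=\Xi_0h_0\det^{2r-2\kappa+2}$. On $\beta_2=0$ this function is $\Nm(\det x_0)^{r-\kappa+1}$, which spans the $(\kappa-1)$-admissible functions for $t=0$.
\end{proof}

We turn to the top of the tower. For $m=2w$ and a Schwartz function $\phi$ on $K_{S'}^{m\times r}$, let $\theta(\phi)$ be the theta series of weight $w$ on $G_r$ attached to the Hermitian form $1_m$. We use the trivial splitting character, and the characteristic function of the integral matrices outside $S'$.

\begin{lemma}\label{lem:basis}
For large $w$ every cusp form of weight $w$ on $G_r$ which is unramified outside $S'$ has the form $\theta(\phi)$.
\end{lemma}

\begin{proof}
This is B\"ocherer's argument \cite{Bo}. Let $\Theta$ be the space of the $\theta(\phi)$, and let $w>2r$. Every element of $I_{2r,v}(1,w)$ is then a Siegel--Weil section for our Hermitian space \cite{KS}. By strong approximation and our hypothesis on $S'$, the genus of the standard lattice over $\OO_K[1/S']$ has one class. So the Siegel--Weil formula \cite{Ic} shows that any Eisenstein series of weight $w$ on $G_{2r}$, with trivial character and spherical outside $S'$, restricts to an element of $\Theta\otimes\Theta$.

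The open orbit is isomorphic to $G_r$. At $S'$ choose the section supported on it which is the characteristic function of a given level subgroup. Integration against the second variable is then a bijection on the cusp forms of weight $w$ and this level. Indeed the archimedean doubling integral is non-zero, and so is the absolutely convergent Euler product of the unramified ones \cite{GPR,Li}. The image lies in $\Theta$.
\end{proof}

\begin{proposition}\label{prop:top}
There is a $t$ with $\cK_t(r)\neq0$.
\end{proposition}

\begin{proof}
Assume the contrary. Fix a Schwartz function $\phi'$ on $\Her_r(\QQ_{S'})$, supported on non-singular matrices, with $\phi'(1)\neq0$. Put $f'=f^{\phi'}$. For $m=2w$ let $f$ be the section on the big cell attached to $\phi_1(\beta_1)\phi(x)\phi'(\beta_2-x^*x)$, where $\phi_1$ is the characteristic function of a small neighbourhood of $1_m$. Let $\Xi$ be the characteristic function of the matrices in $\Her_r(\ZZ_\ell)$ with unit determinant. Then $h(x)=\Xi(x^*x)$, for integral $x$, is $r$-admissible.

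If $\beta_1=1_m$ and $\gamma=\beta_2-x^*x$, then $\det\beta=\det\gamma$. If $\beta$ is integral at $v\notin S$, the reduction formula for Siegel polynomials gives $F_v(\beta,X)=F_v(\gamma,v^mX)$, as $m$ is even. Hence \eqref{eq:coeff} shows that the coefficient of index $\beta_1=1_m$ of $\EE_n(\kappa,f)^h|_{G_m\times G_r}$ at $g_1=1$ is
$$
c_nc_r^{-1}\,\theta(\phi)^\Xi\cdot\EE_r(\kappa-w,f').
$$
To be precise, this is first checked for integers $\kappa>n$ at the points $g_2\in M_r(\QQ_{S'})\times M_r(\ZZ_\ell)$. These meet every connected component, and only non-singular $\gamma$ occur there. Then we let $\kappa$ tend to $r$. Since $U(F_1^\Xi F_2)=U(F_1F_2^\Xi)$, our assumption gives
$$
\Lambda\big(\theta(\phi)\cdot\EE_r(r-w,f')^\Xi\big)=0 .
$$

Fix an integer $\kappa_0>r$ and put $\cE=\EE_r(\kappa_0,f')^\Xi$. This is a classical form, invariant under $M_r(\ZZ_\ell)$, and its coefficient of index $1_r$ is non-zero. Let $w$ tend to $\infty$ and to $r-\kappa_0$ in $\cW$. Lemma \ref{lem:basis} and Proposition \ref{prop:igusa}(b) yield
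\begin{equation}\label{eq:ideal}
\Lambda\big(\cV^\cusp_{r,r-\kappa_0}\cdot\cE\big)=0
\end{equation}
at every tame level. The same holds for all translates of $\cE$ under $G_r(\QQ_{S'})$, since we may translate $f$.

By strong approximation these translates have no common zero. The same is then true of finitely many of them, say $\cE^{(1)},\dots,\cE^{(s)}$. On the minimal compactification their common zeros lie in the boundary. By the Nullstellensatz every high power of a classical cusp form of level prime to $\ell$ is therefore a sum $\sum g_i\cE^{(i)}$ with $M_r(\ZZ_\ell)$-invariant cusp forms $g_i$.

Now let $F\in\cV_{r,r}^\cusp$ be integral, $L$-rational and of tame level $\cU$. Choose a classical cusp form $F_1$ of level $\cU G_r(\ZZ_\ell)$ with the same reduction as $F$, and of weight $\equiv r\bmod\ell-1$. Take $Q=\ell^{2j}$ large as in \eqref{eq:frob}, and $a\in\ZZ_\ell$ such that $F_2=F_1^Q\Ha^a$ has weight $r$. Then $\Lambda(F_2)=0$ by \eqref{eq:ideal}, so that
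$$
\Lambda(F)=\Lambda(F-U^jF_2).
$$
By \eqref{eq:frob} the cuspidal form $F-U^jF_2$ is divisible by a uniformizer $\varpi$ of $L$. Hence the norm of $\Lambda$ on $\cV_{r,r}^\cusp$ is at most $|\varpi|$ times itself. This contradicts Proposition \ref{prop:bottom}.
\end{proof}

\section{A general non-vanishing criterion}\label{sec:criterion}

The main result of this section is

\begin{theorem}\label{thm:criterion}
Let $\pi$, $V$ and $\chi$ be as in the Notation. If $\Sel(V\otimes\chi^{-1}\varepsilon^j)=0$ for all $j\geq0$, then
$$
L(\tfrac12,\pi\otimes\chi)\,L(\tfrac12,\pi\otimes\chi\eta)\neq0 .
$$
\end{theorem}

We first collect what we need on abelian Selmer groups. Put $R_d=L[u]/(u^d)$.

\begin{lemma}\label{lem:abelian}
{\rm (a)} We have $\Sel(\chi^{-2}\varepsilon^j)=0$ for all large $j$.

{\rm (b)} Let $\kappa\leq r$ be an integer and $\theta=\chi^{-2}\varepsilon^{1+2r-2(\kappa+u)}:\Gamma\to R_d^\times$. Then $\dim_L\Sel(\theta)\leq\ord_\kappa\lambda_{2r}$.
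\end{lemma}

\begin{proof}
By the hypothesis on $\chi$ the local cohomology of these characters vanishes above $S'$. So Selmer classes are everywhere locally trivial. Restriction embeds them into the equivariant homomorphisms on the unramified Iwasawa module $X_\infty$ of $K(\chi,\mu_{\ell^\infty})$. As $X_\infty\otimes\QQ_\ell$ is finite-dimensional, we get (a).

In (b) put $j=1+2r-2\kappa$, which is odd and positive. By Shapiro's lemma $\Sel(\theta)$ is the sum of the corresponding groups over $\QQ$ for the odd character $\theta$ and the even character $\theta\eta$. The cohomology group $H^1$ of $\chi^{-2}\eta\varepsilon^j$ over $\ZZ[1/S]$ vanishes. For $j\geq3$ this follows from Soul\'e's theorem $H^2=0$ \cite{So} and the Euler characteristic formula. For $j=1$ it follows from Dirichlet's $S$-unit theorem. So the even part is zero.

The dimension of the odd part is at most the multiplicity of $\chi^{-2}\varepsilon^j$ in $X_\infty\otimes L$. By the main conjecture \cite{MW}, read in our normalization of class field theory, this is the order at $s=j$ of $L_\ell(s,\chi^{-2}\omega^{1-j})$, where $\omega$ is the Teichm\"uller character. This function, at $s=j-2u$, divides $\lambda_{2r}(\kappa+u)$.
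\end{proof}

\begin{proposition}\label{prop:climb}
Assume \eqref{eq:zero} and the hypothesis of Theorem \ref{thm:criterion}. Let $\kappa\leq r$ be an integer, $t\geq1$, and $\cK_{t-1}(\kappa)=0$. Then $\cK_t(\kappa)=0$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\Sel(\chi^{-2}\varepsilon^j)=0$ for all $j>2(r-\kappa)$;
\item[(b)] $t=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $(1\otimes\Lambda)F_t(\kappa,f,h_\kappa)\neq0$. Put $d=1$ in case (a), and $d=1+\ord_\kappa\lambda_{2r}$ in case (b). By Lemmas \ref{lem:hecke} and \ref{lem:tower} the Taylor expansion of $(1\otimes\Lambda)F_t(\kappa+u,f,h_{\kappa+u})$ modulo $u^d$ is an eigenvector in $e\cV_m^\cusp\otimes_LR_d$ which is non-zero modulo $u$. We write $A=A_\kappa$ and $B=B_\kappa$.

{\em The Hecke algebra.} Let $y$ run through the eigensystems of ordinary classical cusp forms of weight $\geq2m$ and of the given tame level, with coefficient rings $\OO_y$. Let $\TT\subseteq\prod_y\OO_y$ be the closed $\OO_L$-subalgebra generated by $U$, the $\langle z\rangle$ and the coefficients of the $H_\fv$. By Chebotarev's theorem it carries a pseudo-character $\tr W$ interpolating the $W_y$. Let $\TT^+$ be the closed subalgebra obtained by adjoining the characteristic polynomials of the $W_{y,\fv}^+$.

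By Proposition \ref{prop:igusa}(a) and Lemma \ref{lem:ordinary}(a), $\TT$ acts on $e\cV_m^\cusp$. Our eigenvector gives a continuous homomorphism $\vartheta:\TT\to R_d$ with
$$
\vartheta(\tr W)=\tr(A_{\kappa+u}\oplus B_{\kappa+u}\oplus V).
$$
Replace $\TT$ by the local factor through which $\vartheta$ factors, and $\TT^+$ accordingly. Deformation rings of determinants are noetherian \cite[Proposition 3.7]{Ch}. Hence $\TT$ is noetherian, and $\TT^+$ is finite over $\TT$.

Let $R$ be the completion of $\TT[1/\ell]$ at the kernel of $\vartheta\bmod u$. It is reduced, and it maps onto $R_d$ because of the eigenvalue of $\langle z\rangle$. Put $\cA=(\TT[\Gamma]/\ker\tr W)\otimes_\TT R$. This is a finite torsion-free Cayley--Hamilton $R$-algebra, and $\Gamma$ acts continuously on its modules of finite length. It is residually multiplicity free, hence a generalized matrix algebra \cite[Theorem 1.4.4]{BC}.

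{\em The local condition.} At a point of $\TT^+$ above $\vartheta\bmod u$, each $W_\fv^+$ is an $m$-dimensional sum of constituents of $A\oplus B\oplus V$. By Lemmas \ref{lem:ordinary}(b) and \ref{lem:hecke}, the character $\delta$ agrees on $\OO_{K,\ell}^\times\ell^\ZZ$ with the one defined by $A\oplus V^+$. So $W_\fv^+$ and $A\oplus V^+$ have the same sum of Hodge--Tate weights. They also have the same sum of Frobenius weights, when taken over both places. The Frobenius weights are $\geq0$ on $A$, equal to $-1$ on $V$, and $\leq-2$ on $B$. Hence $W_\fv^+$ contains $A$ and no constituent of $B$. The Hodge--Tate weights now force $W_\fv^+=A\oplus V^+$, up to semisimplification.

Choose $a\in L[\Gamma_\fv]$ with the single eigenvalue $1$ on $A\oplus V^+$ and the single eigenvalue $0$ on $B\oplus V^-$. By Hensel's lemma its characteristic polynomial factors over $R$ as $P^+P^-$, with corresponding idempotents $e^\pm\in\cA$. By uniqueness $P^+$ is the characteristic polynomial of $a$ on $W_\fv^+$ over $\TT^+\otimes_\TT R$. The identity $P^+(a)\,g\,P^-(a)=0$ for $g\in\Gamma_\fv$ holds on every $W_y$, hence in $\cA$. So $e^+\mathcal M$ is $\Gamma_\fv$-stable for every $\cA$-module $\mathcal M$. We conclude:
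\begin{itemize}
\item[$(*)$] An extension of $\cA$-modules, whose quotient is a character of $A$ and whose submodule is $V$ or a character of $B$, defines a Selmer class. The same holds over $R_d$.
\end{itemize}

{\em Irreducibility.} Let $e_A\in\cA$ be an idempotent belonging to $A$. We claim that $(1-e_A)\cA e_A$ is non-zero at every minimal prime of $R$. Otherwise, over an algebraic closure of the residue field, $W$ has a summand $A'$ deforming $A$. Extend the map from $\TT$ to this field to $\TT^+$. Its kernel $\mathfrak q$ is a minimal prime, by flatness. The eigenvalues of $a$ show that $A'|_{\Gamma_\fv}$ is a sum of constituents of $W_\fv^+$, for both $\fv\mid\ell$. These are relations between pseudo-characters with values integral over $\TT^+/\mathfrak q$. As $\TT^+$ is noetherian and embeds into $\prod\OO_y$, some $y$ factors through $\TT^+/\mathfrak q$. Specializing at $y$ contradicts Lemma \ref{lem:ordinary}(c).

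{\em Case (a).} By the claim, the projective module $\cA e_A$ has a constituent outside $A$. So there is a non-split extension as in $(*)$. It gives a non-zero class in $\Sel(V\otimes\chi^{-1}\varepsilon^j)$ with $j\geq0$, or in $\Sel(\chi^{-2}\varepsilon^j)$ with $j>2(r-\kappa)$. Both are excluded.

{\em Case (b).} There are three blocks $A$, $B$, $V$. Write $\cA_{XY}$ for the $R$-module of matrix entries from $Y$ to $X$. By \cite[Theorem 1.5.5]{BC} and $(*)$ we have injections
\begin{align*}
\Hom_R(\cA_{VA}/\cA_{VB}\cA_{BA},L)&\to\Sel(V\otimes A^{-1})=0,\\
\Hom_R(\cA_{BA}/\cA_{BV}\cA_{VA},R_d)&\to\Sel(B_{\kappa+u}A_{\kappa+u}^{-1}).
\end{align*}
Hence $\cA_{VA}=\cA_{VB}\cA_{BA}$. The ideal $\cA_{BV}\cA_{VB}$ lies in the reducibility ideal, which maps to zero in $R_d$. So the source of the second injection is $\Hom_R(\cA_{BA},R_d)$. By the claim $\cA_{BA}$ is a faithful $R$-module, and its Fitting ideal is zero. Therefore this source has dimension at least $d$. This contradicts Lemma \ref{lem:abelian}(b).
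\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Assume \eqref{eq:zero}. Then $\cK_0(r)=0$ by Proposition \ref{prop:bottom}. Applying Propositions \ref{prop:climb}(b) and \ref{prop:shift} in turn, we get $\cK_0(\kappa)=0$ for all integers $\kappa\leq r$. If $\kappa$ is sufficiently negative, Lemma \ref{lem:abelian}(a) and Proposition \ref{prop:climb}(a) give $\cK_t(\kappa)=0$ for all $t$. These integers are dense in $\cW$. By continuity $\cK_t(r)=0$ for all $t$, contradicting Proposition \ref{prop:top}.
\end{proof}

\section{Selmer groups of twists of prime conductor}\label{sec:selmer}

Fix an elliptic curve $E/\QQ$ without CM, a Dirichlet character $\psi$, and an odd integer $k_0\geq1$. In this section $k\leq k_0$ is odd and positive, and $K=\QQ(i)$. Let $S_0$ consist of $2$ and the primes where $E$ or $\psi$ ramifies. Put $V_k=\Sym^kV_\ell(E)\otimes\varepsilon^{(1-k)/2}$.

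\begin{theorem}\label{thm:selmer}
For all $p$ in a set of density one there is a prime $\ell\mid p-1$ with the following properties. It lies outside $S_0$, is ordinary for $E$, splits in $K$, and is prime to the order of $\psi$. Every character $\chi$ of conductor $p$ and order $\ell$ satisfies $\chi(v)\neq1$ for $v\in S_0\cup\{\ell\}$. Finally, with $S=S_0\cup\{\ell,p\}$,
$$
\Sel(V_k\otimes(\psi\chi)^{-1}\varepsilon^j)=0\qquad\text{for all $k$ and all $j\in\ZZ$.}
$$
\end{theorem}

Let $\mathscr L$ be the set of sufficiently large primes $\ell$ such that $\ell\equiv1$ modulo $4$ and modulo the order and the conductor of $\psi$, and such that $a_\ell(E)^j\not\equiv0,1\bmod\ell$ for $1\leq j\leq k_0$. The last condition excludes a set of density zero. Indeed $a_\ell\in\{0,\pm1\}$ has density zero \cite{Se2}, and each of the other $O(\sqrt x)$ values of $a_\ell$ excludes $O(\log x)$ primes $\ell\leq x$. So $\sum_{\ell\in\mathscr L}1/\ell=\infty$.

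Fix a finite subset $\mathscr L_0\subseteq\mathscr L$, and let $\Omega$ be the compositum of $K(\psi)$ and the $\QQ(E[\ell])$, $\ell\in\mathscr L_0$. By Serre's open image theorem \cite{Se1},
$$
\Gal(\Omega/\QQ)=\Gal(K(\psi)/\QQ)\times\prod_{\ell\in\mathscr L_0}\GL_2(\FF_\ell).
$$

For $\ell\in\mathscr L_0$ let $\mathscr X_\ell$ be the set of the reductions modulo $\ell$ of the representations $V_k\otimes\psi^{-1}\eta^i\varepsilon^j$. These are at most $(k_0+1)\ell$ absolutely irreducible $\FF_\ell[G_\QQ]$-modules. Put $X^*=X^\vee(1)$. Locally at $\ell$, neither $X\in\mathscr X_\ell$ nor $X^*$ has a trivial constituent.

Let $\Sel(X)\subseteq H^1(\QQ,X)$ consist of the classes which are unramified outside $\ell$ and trivial in $H^1(\QQ_\ell,X^-)$. Define $\Sel(X^*)$ in the same way. The local conditions for $X$ and $X^*$ are orthogonal complements. Both $X^+$ and the invariants of complex conjugation have half the dimension of $X$. So the formula of Greenberg and Wiles gives $\dim\Sel(X)=\dim\Sel(X^*)$.

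Represent the Selmer classes linearly by cocycles. For $c\in\Sel(X)$ and $c'\in\Sel(X^*)$ the class of $c\cup c'$ is locally trivial, hence trivial. Choose $\mu_\ell$-valued cochains $\tau_X(c,c')$, bilinear in $(c,c')$ and unramified outside $S_0\cup\{\ell\}$, with
$$
d\tau_X(c,c')=c\cup c'.
$$
Let $\Omega_\ell$ be the extension of $\Omega$ cut out by all these cocycles and cochains and by the $v^{1/\ell}$, $v\in S_0\cup\{\ell\}$. It is Galois over $\QQ$, of $\ell$-power degree over $\Omega$. Let $Z_\ell$ be the commutator subgroup of $\Gal(\Omega_\ell/\Omega)$. The cocycles vanish on $Z_\ell$, so that $\tau_X(z\gamma)=\tau_X(z)+\tau_X(\gamma)$ for $z\in Z_\ell$.

\begin{lemma}\label{lem:uniform}
Let $z$ be uniformly distributed in $Z_\ell$. The bilinear forms $\tau_X(z)$ belonging to different pairs $\{X,X^*\}$ are independent. For $c\neq0$ the linear form $\tau_X(c,\cdot)(z)$ on $\Sel(X^*)$ is uniformly distributed.
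\end{lemma}

\begin{proof}
The central element $-1\in\GL_2(\FF_\ell)$ acts as $-1$ on $X$, so $H^1(\Omega/\QQ,X)=0$. By absolute irreducibility the evaluation map
$$
G_\Omega\to\prod_X\Hom(\Sel(X),X)
$$
is surjective, where $X$ runs through the isomorphism classes of the members of $\mathscr X_\ell$ and their duals. For $g,g'\in G_\Omega$ we have
$$
\tau_X(c,c')([g,g'])=\langle c(g'),c'(g)\rangle-\langle c(g),c'(g')\rangle .
$$
Choosing $g$ and $g'$ supported on a single pair $\{X,X^*\}$ gives the independence. If $X\not\cong X^*$, these values span all bilinear forms. If $X\cong X^*$, the pairing on $X$ is alternating, and they span all symmetric forms. In both cases every linear form occurs as $\tau_X(c,\cdot)(z)$.
\end{proof}

Call $\gamma\in\Gal(\Omega_\ell/\QQ)$ {\em suitable} if
\begin{enumerate}
\item[(i)] $\gamma$ is trivial on $\mu_\ell$ and has no eigenvalue $1$ on any $X\in\mathscr X_\ell$;
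\item[(ii)] $\gamma$ moves $v^{1/\ell}$ for every $v\in S_0\cup\{\ell\}$.
\end{enumerate}

\begin{lemma}\label{lem:height}
Let $p\notin S_0\cup\mathscr L_0$ have a suitable Frobenius element $\gamma$, and let $\chi$ have conductor $p$ and order $\ell$. Then $\chi(v)\neq1$ for $v\in S_0\cup\{\ell\}$. If one of the Selmer groups of Theorem \ref{thm:selmer} is non-zero, there are $X\in\mathscr X_\ell$ and $0\neq c\in\Sel(X)$ with
\begin{equation}\label{eq:height}
\tau_X(c,\cdot)(\gamma)=\rho_X(c).
\end{equation}
Here $\rho_X(c)$ is a linear form on $\Sel(X^*)$ which is homogeneous in $c$ and depends on $p$ and $\chi$ only through the coset $Z_\ell\gamma$.
\end{lemma}

\begin{proof}
Identify $\mu_\ell$ with $\FF_\ell$. Let $\xi:G_\QQ\to\FF_\ell$ be the character of conductor $p$ with ${\rm inv}_p(\xi\cup y)=y(\gamma)$ for unramified $y\in H^1(\QQ_p,\mu_\ell)$. We apply reciprocity to the product of $\xi$ with the Kummer class of $v\in S_0\cup\{\ell\}$. It shows that $\xi(\Fr_v)$ is determined by $Z_\ell\gamma$, and is non-zero by (ii).

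By Shapiro's lemma a non-zero Selmer class gives a class over $\QQ$ for a lattice $T\otimes\chi^{-1}$ over $\ZZ_\ell[\zeta_\ell]$, where $T$ lifts some $X\in\mathscr X_\ell$. We may assume that it is not divisible by $\zeta_\ell-1$. Its image in $H^1(\QQ_\ell,T^-\otimes\chi^{-1})$ is zero, since this group is torsion-free.

The class is also unramified at $v\in S_0$. Indeed $H^1(I_v,T)$ is torsion-free for large $\ell$, because inertia acts on $V_\ell(E)$ through a finite group of bounded order or as on a twisted Tate curve. Its rank is less than $\ell-1$, so the primitive $\ell$-th root of unity $\chi(v)$ is not an eigenvalue of Frobenius on it.

We reduce modulo $(\zeta_\ell-1)^2$. For a suitable parameter $Y$ the module becomes $X[Y]/(Y^2)$, twisted by $1+\xi Y$. The class is represented by $c+Yc_1$, where $dc_1=-\xi\cup c$ and $c$ is non-trivial. By (i) the local cohomology of $X$ at $p$ vanishes, so $c\in\Sel(X)$. For $c'\in\Sel(X^*)$ consider the $2$-cocycle
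$$
b=c_1\cup c'-\xi\cup\tau_X(c,c').
$$
At $v\in S_0\cup\{\ell\}$, two local lifts of $c$ which satisfy the local condition differ by $Y$ times a cocycle satisfying the local condition. Such a cocycle is orthogonal to $c'$. Hence ${\rm inv}_v(b)$ depends only on $c$, $c'$ and $\xi(\Fr_v)$.

At $p$ we have $c=dx$ with $x=(\gamma-1)^{-1}c(\gamma)$, and $c_1=\xi\cup x$ up to a coboundary. Therefore
$$
{\rm inv}_p(b)=\langle x,c'(\gamma)\rangle-\tau_X(c,c')(\gamma).
$$
The invariants outside $S$ vanish, and the sum of all invariants is zero. This is \eqref{eq:height}. (For those $c$ which have no such local lifts we put $\rho_X(c)=0$.)
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:selmer}]
Let $\gamma$ be uniformly distributed in the Galois group of the compositum of the $\Omega_\ell$, $\ell\in\mathscr L_0$. Say that $\ell$ is {\em good} for $\gamma$ if $\gamma$ is suitable on $\Omega_\ell$ and \eqref{eq:height} has no solution $c\neq0$.

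Fix $\gamma$ on $K(\psi)$. Condition (i) asks for determinant $1$ on $E[\ell]$ and excludes a bounded number of traces. So it has probability at least $1/(2\ell)$, independently for the various $\ell$.

Next fix $\gamma$ on $\Omega$, satisfying (i). The scalar matrices show that $H^1(\Omega/\QQ,\mu_\ell)=0$. By Kummer theory (ii) has probability $(1-1/\ell)^{\#S_0+1}$.

Finally fix a suitable coset $Z_\ell\gamma$, and let $d=\dim\Sel(X)$. By Lemma \ref{lem:uniform} a given line in $\Sel(X)$ solves \eqref{eq:height} with probability $\ell^{-d}$. So some line does with probability at most $1/(\ell-1)$. By independence there is no solution for any $X$ with probability at least
$$
\Big(1-\frac2{\ell-1}\Big)^{(k_0+1)\ell}.
$$

The last two probabilities are bounded below independently of $\ell$, and the $\Omega_\ell$ are linearly disjoint over $\Omega$. Hence the probability that no $\ell$ is good is at most $\prod_{\ell\in\mathscr L_0}(1-C/\ell)$, with $C>0$ independent of $\mathscr L_0$. By Chebotarev's theorem and Lemma \ref{lem:height} this bounds the upper density of the primes $p$ for which the theorem fails. The product tends to $0$ as $\mathscr L_0$ exhausts $\mathscr L$.
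\end{proof}

\section{The $p$-adic symmetric powers of elliptic curves}

\begin{theorem}\label{thm:main}
Let $E/\QQ$ be an elliptic curve without CM, $\psi$ a Dirichlet character and $k_0\geq1$. For every $p$ in a set of primes of natural density one there is an even character $\chi$ of conductor $p$ such that
$$
L\Big(\frac{k+1}{2},\Sym^kE\otimes\psi\chi\Big)\neq0\qquad\text{for all odd }k\leq k_0 .
$$
\end{theorem}

\begin{proof}
Take $p$, $\ell$ and $\chi$ as in Theorem \ref{thm:selmer}. The character $\chi$ has odd order, so it is even. By Newton and Thorne \cite{NT}, $V_k$ is attached to a self-dual cuspidal representation $\pi_k$ of $\GL_{k+1}(\Ad_\QQ)$, which is cohomological with constant coefficients. The representation $V_k$ is ordinary at $\ell$ and absolutely irreducible on $\Gamma$. The character $\psi\chi$ is unramified at $\ell$, and its order on each $\Gamma_\fv$ above $S$ is divisible by $\ell$. So Theorem \ref{thm:criterion} applies to $\pi_k$ and $\psi\chi$.
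\end{proof}

For odd $k$ the representation $\pi_k\otimes\psi$ has a Shalika model. Let $p$ be a prime of good ordinary reduction at which $\psi$ is unramified. By \cite[Theorem B]{DJR}, which extends \cite{AG}, there is a bounded measure $\mu_k$ on $\ZZ_p^\times$ whose integral against any ramified character $\chi$ of finite order is a non-zero multiple of $L(\frac12,\pi_k\otimes\psi\chi)$. This is the $p$-adic $L$-function of $\Sym^kE\otimes\psi$.

\begin{corollary}\label{cor:main}
For all $p$ in a set of density one the measures $\mu_k$, for odd $k\leq k_0$, are non-zero. For these $p$ there is a character $\chi$ modulo $p$ such that
$$
L\Big(\frac{k+1}{2},\Sym^kE\otimes\psi\chi\nu\Big)\neq0
$$
for all odd $k\leq k_0$ and all but finitely many characters $\nu$ of $p$-power order and $p$-power conductor.
\end{corollary}

\begin{proof}
The ordinary primes have density one \cite{Se2}. With $\chi$ as in Theorem \ref{thm:main}, the branch of $\mu_k$ through $\chi$ is a non-zero power series with bounded coefficients. By the Weierstra\ss{} preparation theorem it has finitely many zeros.
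\end{proof}

Finally let $\psi=1$ and consider the Rankin--Selberg measure of \cite{KMS,Ja1} for the pair $(\Sym^aE,\Sym^{a-1}E)$. Its period is non-zero by Sun's theorem \cite{Sun}. It interpolates the products of the twisted central values of $\Sym^kE$ for $k=1,3,\dots,2a-1$. By Theorem \ref{thm:main} it is non-zero for a set of $p$ of density one. The case $a=2$ shows that the $p$-adic symmetric cube, defined in \cite[section 6]{Ja1} as the quotient of this measure by the $p$-adic $L$-function of $E$, is non-zero for these $p$.

\end{document}
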